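\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbf{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\pf}{\noindent \emph{Proof:} }
\newcommand{\done}{$\Box$\vspace{5mm}}

\begin{document}
\title{Finite time blowup below the ground state for the focusing, $\dot{H}^{1}$-critical, nonlinear Schr{\"o}dinger equation when $d \geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent \textbf{Abstract:} We prove that a solution of the focusing, energy-critical nonlinear Schr{\"o}dinger equation in dimension $d \geq 3$ blows up in finite time whenever $u_{0} \in \dot{H}^{1}(\R^{d})$ has smaller energy and larger gradient than the ground state. No symmetry, finite variance or finite mass is assumed. We also prove finite time blowup at negative energy for energy-supercritical powers. The proof uses an interaction Morawetz estimate localized to low frequencies, with coefficients constructed by induction on frequency.

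\section{Introduction}

We study the focusing initial value problem
\begin{equation}\label{nls}
i u_{t} + \Delta u = -|u|^{\alpha} u, \qquad u(0,x) = u_{0}(x), \qquad x \in \R^{d}, \quad d \geq 3, \quad \alpha \geq \frac{4}{d - 2}.
\end{equation}
If $u$ solves (\ref{nls}), so does $\lambda^{2/\alpha} u(\lambda^{2} t, \lambda x)$. When $\alpha = \frac{4}{d - 2}$ this scaling preserves the $\dot{H}^{1}$ norm and (\ref{nls}) is called energy-critical. Larger powers are called energy-supercritical. We write
\begin{equation}
A(t) = \| \nabla u(t) \|_{L^{2}}, \qquad P(t) = \int |u(t,x)|^{\alpha + 2} dx, \qquad E(u(t)) = \frac{A(t)^{2}}{2} - \frac{P(t)}{\alpha + 2}.
\end{equation}

\begin{definition}\label{dsol}
A solution on an interval $I$ is a function
$$u \in C^{0}_{t}(I; \dot{H}^{1} \cap L^{\alpha + 2}) \cap L^{2\alpha + 2}_{loc}(I \times \R^{d})$$
which satisfies (\ref{nls}) in the sense of distributions and has constant energy $E$.
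\end{definition}

\begin{theorem}\label{tlocal}
Let $\alpha = \frac{4}{d - 2}$ and $u_{0} \in \dot{H}^{1}$. There is a unique maximal lifespan solution which lies in $L_{t,x}^{2(d + 2)/(d - 2)}$ on compact time intervals. This norm diverges at a finite endpoint of the lifespan.
\end{theorem}

\pf See \cite{CW}, \cite{KM}, \cite{KV}. \done

\noindent The energy-critical equation has the stationary solution $W(x) = (1 + \frac{|x|^{2}}{d(d - 2)})^{-\frac{d - 2}{2}}$, the ground state. It is an optimizer for the Sobolev inequality \cite{Ta}, and $\| \nabla W \|_{L^{2}}^{2} = \int W^{\frac{2d}{d - 2}} = d E(W)$. The set $E < E(W)$ is the union of two invariant regions, $\| \nabla u \|_{L^{2}} < \| \nabla W \|_{L^{2}}$ and $\| \nabla u \|_{L^{2}} > \| \nabla W \|_{L^{2}}$. The first is now understood.

\begin{theorem}\label{tscat}
Let $\alpha = \frac{4}{d - 2}$. If $E(u_{0}) < E(W)$ and $\| \nabla u_{0} \|_{L^{2}} < \| \nabla W \|_{L^{2}}$, the solution is global and scatters.
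\end{theorem}

\pf See \cite{KM} for radial data when $d = 3, 4, 5$. For general data see \cite{KV} when $d \geq 5$, \cite{D4} when $d = 4$, and the preprints \cite{SZ}, \cite{CH} when $d = 3$. \done

\noindent In the second region one expects the opposite behavior.

\begin{conjecture}\label{conj}
Let $\alpha = \frac{4}{d - 2}$ and $u_{0} \in \dot{H}^{1}(\R^{d})$. If
\begin{equation}\label{hyp}
E(u_{0}) < E(W), \qquad \| \nabla u_{0} \|_{L^{2}} > \| \nabla W \|_{L^{2}},
\end{equation}
then the solution blows up in finite time, both forward and backward.
\end{conjecture}

\noindent All data of negative energy satisfy (\ref{hyp}). The virial arguments of \cite{G} and \cite{OT} give the conjecture under additional hypotheses.

\begin{theorem}
Conjecture \ref{conj} holds if $|x| u_{0} \in L^{2}$, or if $u_{0}$ is radial and $u_{0} \in L^{2}$.
\end{theorem}

\pf See \cite{KM}, \cite{KV}. \done

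\noindent Without symmetry or finite variance, \cite{DWZ} proved the following alternative for even integers $\alpha \geq \frac{4}{d - 2}$ and negative energy data in $H^{s}$, $s > s_{c} = \frac{d}{2} - \frac{2}{\alpha}$. Either the solution blows up in finite time, or it is global and its $L^{q}$ norms, $q > \alpha + 2$, are unbounded. Whether the second case occurs was left open there. A similar alternative for the cubic equation on $\R^{3}$ is in \cite{HR}. Its second case was recently excluded in \cite{Y}, and \cite{Half} treats $0 < s_{c} \leq \frac{1}{2}$. These works concern finite mass and energy-subcritical powers. Our main result is

\begin{theorem}\label{tmain}
Conjecture \ref{conj} is true for every $d \geq 3$.
\end{theorem}

\noindent Together with theorem \ref{tscat}, which we do not use, this decides between scattering and finite time blowup for every $u_{0} \in \dot{H}^{1}$ with $E(u_{0}) < E(W)$. The solution $W$ shows that the threshold cannot be raised in the following sense: it is global and has equality in both parts of (\ref{hyp}). Our second result holds at all energies. Throughout the paper
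\begin{equation}
k = \frac{4}{\alpha} \leq d - 2, \qquad n = \lfloor k \rfloor + 1, \qquad \text{so that } n \alpha > 4.
\end{equation}

\begin{theorem}\label{tsuper}
Let $d \geq 3$ and $\alpha \geq \frac{4}{d - 2}$. Every solution on $[0, \infty)$ satisfies
\begin{equation}\label{liminf}
\liminf_{t \rightarrow \infty} \| \nabla u(t) \|_{L^{2}}^{2} \leq \frac{2 n \alpha}{n \alpha - 4} E(u_{0}).
\end{equation}
In particular, no solution of negative energy exists on a half line.
\end{theorem}

\noindent \textbf{Remark:} In the energy-critical case the constant is $2(d - 1)$. The solutions in \cite{DWZ} lie in $L_{t,x}^{\alpha(d + 2)/2}$ on compact time intervals, and $\frac{\alpha(d + 2)}{2} \geq 2\alpha + 2$. Thus they satisfy definition \ref{dsol}, and theorem \ref{tsuper} answers the question of \cite{DWZ}.\vspace{5mm}

\noindent \textbf{Outline of the Proof.} Our argument resembles the scheme by which Dodson \cite{D} proved scattering for the mass-critical equation. There the interaction Morawetz action of \cite{CKSTT2} is truncated to low frequencies (compare \cite{CKSTT4}). An estimate proved by induction on frequency, relative to a moving Galilean frame, shows that the errors are a small fraction of the main term on arbitrarily long time intervals.

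In \cite{D} the induction controls a Strichartz norm of an almost periodic solution. Our solution has no compactness, and we will not estimate its Strichartz norms. We run an induction on the coefficients of the Morawetz action instead. Let $\rho = |u|^{2}$, $j = 2 \operatorname{Im}(\bar{u} \nabla u)$, and let $G_{r}$ be the Gaussian of width $r$. Our action is a multiple of
\begin{equation}\label{heur}
-\int r^{2} \int j \cdot \Gamma_{r} \Big( G_{r} * \frac{\nabla G_{r} * \rho}{\epsilon r^{-k} + G_{r} * \rho} \Big) dx \, \frac{dr}{r}.
\end{equation}
If $\Gamma_{r}$ were the identity and the denominator were constant, the inner integral would be an interaction Morawetz action with both densities truncated to frequencies $\lesssim 1/r$. The matrix $\Gamma_{r}(t,x)$ is determined recursively by the frequencies below $1/r$. The result is the following estimate.

\begin{theorem}\label{tmor}
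Let $u$ be a solution on $I \ni 0$ with $u(t) \neq 0$ for all $t$, and let $\delta > 0$. There is a constant $C_{\ast} > 0$, depending on $u_{0}$ and $\delta$, with the following property. For every $[0, T] \subset I$ there are $M \in C^{1}([0, T])$ and real symmetric matrices $\cB(t,x)$ such that, at every $t \in [0, T]$,
\begin{equation}\label{m1}
-\delta \leq \cB \leq 1 + \delta, \qquad \| \cB \|_{BMO} \leq \delta, \qquad \int_{\{ \tr \cB < n - \delta \}} |u|^{\alpha + 2} dx \leq \delta (1 + A^{2}),
\end{equation}
\begin{equation}\label{m2}
M' \leq 4 A^{2} - 4 \int \nabla |u| \cdot (1 - \cB) \nabla |u| \, dx - \frac{2\alpha}{\alpha + 2} \int (\tr \cB) |u|^{\alpha + 2} dx + \delta (A^{2} + P),
\end{equation}
\begin{equation}\label{m3}
|M(t)| \leq \delta A(t) \Big( C_{\ast} + \int_{0}^{T} A(t') dt' \Big).
\end{equation}
\end{theorem}

\noindent This is a virial inequality in at least $n$ directions at every point where $u$ concentrates. Since $n\alpha > 4$, it makes $M'$ negative when $A$ is large. When $A$ is bounded and (\ref{hyp}) holds, the $BMO$ bound and the sharp Sobolev inequality make $M'$ negative as well. The small factor in (\ref{m3}) takes the place of finite mass.

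Several ideas are borrowed. Weights that depend on the solution appear in \cite{Dfoc} and \cite{SZ}, and were used to prove blowup in \cite{Y} and \cite{Half}. Virial identities in fewer than $d$ directions were used in \cite{Ma}. Building a bounded function by correcting it one scale at a time goes back to \cite{U}; see also \cite{BB}. Lemma \ref{lmono} is in the spirit of the monotonicity formula of \cite{Hu} and uses the matrix Harnack inequality of \cite{Ha}. As in \cite{BHL}, the last step is a first order superlinear differential inequality.\vspace{5mm}

\noindent \textbf{Outline of the Paper:} In \S 2 we collect facts about the frequency truncated densities and prove a monotonicity formula. In \S 3 we carry out the induction on frequency. Theorem \ref{tmor} is proved in \S 4, and theorems \ref{tmain} and \ref{tsuper} in \S 5.

\section{The frequency truncated densities}

\noindent \textbf{Conservation laws:} Let $v = j/\rho$ and $q = \nabla \rho/\rho$, both set to zero where $\rho = 0$, and let $p = \frac{2\alpha}{\alpha + 2} |u|^{\alpha + 2}$. Almost everywhere,
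$$4 \operatorname{Re} (\nabla u \otimes \nabla \bar{u}) = \rho (v \otimes v + q \otimes q), \qquad \rho \, q \otimes q = 4 \nabla |u| \otimes \nabla |u|.$$
In particular $\int \rho (|v|^{2} + |q|^{2}) = 4A^{2}$. In the sense of distributions,
\begin{equation}\label{cons}
\partial_{t} \rho + \dv j = 0, \qquad \partial_{t} j + \dv (\rho \, v \otimes v + \rho \, q \otimes q) = \nabla \Delta \rho + \nabla p.
\end{equation}
The usual computation is justified by mollifying in $x$, since $|u|^{\alpha} u \in L^{2}_{loc}$. By Sobolev embedding $\rho \in C_{t}^{0} L^{d/(d - 2)}$ and $j, \nabla \rho \in C_{t}^{0} L^{d/(d - 1)}$. Hence, if $X$ is a vector field with $X, \partial_{t} X, \nabla X, \nabla^{2} X \in C_{t}^{0}(L^{d} \cap L^{\infty})$, and $(\nabla X)_{ab} = \partial_{b} X_{a}$,
\begin{equation}\label{virial}
\frac{d}{dt} \int X \cdot j = \int \rho \big[ v \cdot \partial_{t} X + v \cdot (\nabla X) v + q \cdot (\nabla X) q + q \cdot \nabla \dv X \big] - \int p \dv X.
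\end{equation}

\noindent \textbf{Gaussian truncation:} Let $G_{r}(x) = (2\pi r^{2})^{-d/2} e^{-|x|^{2}/2r^{2}}$, so that $r \partial_{r} G_{r} = r^{2} \Delta G_{r}$. Fix $R, \epsilon > 0$. The letters $r$ and $s \in \R$ are always related by $r = r_{s} = R e^{-s}$, so frequency increases with $s$. Define
\begin{equation}
\aligned
&\rho_{s} = G_{r} * \rho > 0, \qquad V_{s} = \frac{G_{r} * j}{\rho_{s}}, \qquad \ell_{s} = \log \rho_{s}, \qquad w_{s} = \frac{r^{k} \rho_{s}}{\epsilon}, \\
&\omega_{s} = \log(1 + w_{s}), \qquad \chi_{s} = \frac{w_{s}}{1 + w_{s}}, \qquad \bar{\chi}_{s} = \frac{1}{w_{s}} \int_{0}^{w_{s}} \frac{\lambda \, d\lambda}{1 + \lambda}, \\
&\zeta_{s} = G_{r} * \omega_{s}, \qquad Y_{s} = -2r^{2} \nabla \zeta_{s}, \qquad H_{s} = \nabla Y_{s} = -2r^{2} \nabla^{2} \zeta_{s}.
\endaligned
\end{equation}
We often omit the subscript $s$, but never from $\rho_{s}$. Note that
\begin{equation}\label{chi}
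\tfrac{1}{2} \chi \leq \bar{\chi} \leq \chi \leq 1, \qquad \nabla \omega = \chi \nabla \ell, \qquad \nabla \bar{\chi} = (\chi - \bar{\chi}) \nabla \ell.
\end{equation}
For $s$ and $t$ in compact sets, $w$, $\partial_{t} w$ and all their spatial derivatives are bounded and continuous in $L^{d} \cap L^{\infty}$.

Given a base point $x$, write $z = x + r\xi$ and
$$\av{F} = \int G_{r}(z - x) F(z) dz, \qquad y = \xi + r \nabla \ell(z).$$
Thus $\xi$ is a standard Gaussian vector, and $\av{r \nabla F} = \av{\xi F}$. Since $G_{r} * F(x + rh) = \av{F e^{h \cdot \xi - |h|^{2}/2}}$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{shift}
r^{i} |\nabla^{i} (G_{r} * F)(x + rh)| \lesssim_{i} e^{|h|^{2}} \av{|F|^{2}}^{1/2}, \qquad i \geq 0.
\end{equation}
Integration by parts gives $\av{|\xi|^{2} |F|^{2}} \leq 2d \av{|F|^{2}} + 4 \av{r^{2} |\nabla F|^{2}}$. With the Gaussian Poincar{\'e} inequality this yields
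\begin{equation}\label{poinc}
\av{(1 + |\xi|^{2}) |F - \av{F}|^{2}} \lesssim \av{r^{2} |\nabla F|^{2}}.
\end{equation}
We will also use the elementary bounds
\begin{equation}\label{wider}
e^{|\xi|^{2}/4} G_{r}(r\xi) \lesssim G_{er}(r\xi), \qquad \rho_{s} \lesssim \rho_{s - 1}, \qquad \chi_{s} \lesssim \chi_{s - 1}, \qquad \omega_{s} \leq \omega_{s - 1} + C.
\end{equation}

\noindent \textbf{Orthogonality:} Let $b$ be a standard Brownian motion in $\R^{d}$. Let $\Ex$ denote integration against the product of $\rho(x) dx$ and Wiener measure, and put $z_{s} = x + b(r_{s}^{2})$. The total measure may be infinite. However, $z_{s}$ has the bounded density $\rho_{s}$, so the measure is $\sigma$-finite on $\mathcal{F}_{s} = \sigma(z_{s'} : s' \leq s)$ and the $L^{2}$ theory of martingales applies. By independence of increments, for $g \in L^{2}(\rho \, dx)$,
\begin{equation}\label{cond}
\Ex[g(x) | \mathcal{F}_{s}] = U(z_{s}), \qquad U = \frac{G_{r} * (\rho g)}{\rho_{s}}.
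\end{equation}
When $s$ is fixed we write $z = z_{s}$, so that $\Ex F = \int \rho(x) \av{F} dx$. Differentiating the Gaussian gives
\begin{equation}\label{diffcond}
r \nabla \ell = -\Ex[\xi | z], \qquad r \nabla U = -\Ex[g(x) \otimes y | z], \qquad 1 + r^{2} \nabla^{2} \ell = \Ex[y \otimes y | z] \geq 0.
\end{equation}
Define the following functions of $x$:
$$c_{s} = \av{V_{s}}, \qquad c^{\ast} = \sup_{s} |c_{s}|, \qquad \gamma_{s}^{2} = r^{2} \av{|\nabla V_{s}|^{2}}, \qquad \tilde{\gamma}_{s}^{2} = r^{2} \av{|\nabla^{2} \ell_{s}|^{2} + |\nabla \ell_{s}|^{4}}.$$
The vector $c_{s}(x)$ is the velocity of the Galilean frame at position $x$ and scale $r$.

\begin{lemma}\label{lorth}
\begin{equation}\label{orth}
\int \rho \Big( |c^{\ast}|^{2} + \int_{\R} (\gamma_{s}^{2} + \tilde{\gamma}_{s}^{2} + |c_{s} - c_{\lceil s \rceil}|^{2}) ds \Big) dx \lesssim A^{2}.
\end{equation}
\end{lemma}

\pf By (\ref{cond}), $V_{s}(z_{s})$ is a martingale closed by $v(x)$, and $c_{s}(x)$ is its average over $b$. Doob's inequality and the orthogonality of martingale differences bound the first and last terms.

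For $U$ as in (\ref{cond}) we have $\int \rho_{s} |U|^{2} \leq \int \rho |g|^{2}$ and
$$(r \partial_{r} - r^{2} \Delta)(\rho_{s} |U|^{2}) = -2r^{2} \rho_{s} |\nabla U|^{2}.$$
Integrating against cutoffs which tend to $1$ gives $2 \iint r^{2} \rho_{s} |\nabla U|^{2} dz \, ds \leq \int \rho |g|^{2}$. Apply this to $g = v$, $U = V$ and to $g = q$, $U = \nabla \ell$.

It remains to show $\int \rho_{s} |\nabla \ell|^{4} \lesssim \int \rho_{s} |\nabla^{2} \ell|^{2}$. If $\psi$ is a cutoff to $|z| \lesssim L$, then
$$\int \psi^{4} \rho_{s} |\nabla \ell|^{4} = -\int \rho_{s} \dv(\psi^{4} |\nabla \ell|^{2} \nabla \ell) \leq \frac{1}{2} \int \psi^{4} \rho_{s} |\nabla \ell|^{4} + C \int \rho_{s} (|\nabla^{2} \ell|^{2} + |\nabla \psi|^{4}).$$
The last term is $O(L^{-2})$ because $\rho_{s} \in L^{d/(d - 2)}$. \done

\begin{lemma}\label{lgrad}
We have $\omega_{s} \leq \zeta_{s} + \frac{d}{2}$ and $r^{2} |\nabla \omega_{s}|^{2} \lesssim 1 + \omega_{s - 1}$. Consequently
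\begin{equation}\label{grad}
\av{e^{|\xi|^{2}/4} r^{2} |\nabla \omega_{s}|^{2}} \lesssim 1 + \zeta_{s - 1}(x).
\end{equation}
\end{lemma}

\pf By (\ref{diffcond}), $r^{2} \nabla^{2} \omega = \chi r^{2} \nabla^{2} \ell + \chi(1 - \chi) r^{2} \nabla \ell \otimes \nabla \ell \geq -1$. Jensen's inequality gives the first claim. Splitting the kernel $\nabla G_{r}$ at $|\xi| = L$ gives $r |\nabla w_{s}| \leq L w_{s} + C e^{-L^{2}/4} w_{s - 1}$. Take $L^{2} = 4 \omega_{s - 1}$ to obtain the second claim. Then (\ref{grad}) follows from (\ref{wider}). \done

\noindent \textbf{A monotonicity formula:} The next lemma drives the induction. The matrix in it may be chosen freely at each $(s,x)$.

\begin{lemma}\label{lmono}
Let $\Pi$ be a symmetric matrix with $0 \leq \Pi \leq 1$ and $\tr(1 - \Pi) \leq k$. Set
\begin{equation}\label{diss}
D^{2} = r^{2} \av{\nabla \omega \cdot \Pi \nabla \omega} + \tfrac{1}{2} \av{\chi \, y \cdot (1 - \Pi) y}.
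\end{equation}
Then at the point $(s,x)$,
\begin{equation}\label{mono}
\tr(\Pi H) \geq \partial_{s} \zeta + D^{2}, \qquad |Y| \lesssim r D.
\end{equation}
\end{lemma}

\pf From $r \partial_{r} w = r^{2} \Delta w + kw$ we get $r \partial_{r} \omega = r^{2} \Delta \omega + r^{2} |\nabla \omega|^{2} + k\chi$. Therefore
\begin{equation}\label{dszeta}
\partial_{s} \zeta = \tr H - \av{r^{2} |\nabla \omega|^{2} + k \chi}.
\end{equation}
Choose coordinates in which $\Pi$ is diagonal and fix an index $i$. Let a prime denote $\partial/\partial \xi_{i}$, and let $SF = F' - \xi_{i} F$. Then $\av{SF} = 0$ whenever $F$ and $F'$ grow polynomially, as they do below. By (\ref{chi}),
$$\omega' = \chi (y_{i} - \xi_{i}), \qquad S \bar{\chi} = \omega' - \bar{\chi} y_{i}, \qquad \omega'' + (\omega')^{2} + \chi = \chi y_{i}' + \omega' (y_{i} - \xi_{i}).$$
Hence $S(\omega' + \bar{\chi} y_{i}) = \omega'' + \omega'(y_{i} - \xi_{i}) + \bar{\chi} y_{i}' - \bar{\chi} y_{i}^{2}$, and
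$$2\omega'' + (\omega')^{2} + \chi = \bar{\chi} y_{i}^{2} + (\chi - \bar{\chi}) y_{i}' + S(\omega' + \bar{\chi} y_{i}).$$
Since $y_{i}' \geq 0$ by (\ref{diffcond}), averaging gives
$$-H_{ii} + \av{(\omega')^{2} + \chi} \geq \tfrac{1}{2} \av{\chi y_{i}^{2}}.$$
Multiply by $1 - \Pi_{ii}$, sum in $i$, and compare with (\ref{dszeta}). This proves the first inequality. For the second, $r \partial_{i} \zeta = \av{\omega'} = \av{\bar{\chi} y_{i}}$. Its square is at most $\min(\av{(\omega')^{2}}, \av{\chi y_{i}^{2}}) \leq 2D^{2}$. \done

\section{Induction on frequency}

Fix $0 < \delta < \frac{1}{10d}$. In this section and the next, implicit constants depend only on $d$, $\alpha$ and $\delta$, and $\kappa > 0$ is small depending on these. We assume that at the times under consideration
\begin{equation}\label{base}
w_{s}(x) \leq 1 \qquad \text{for all } s \leq 0, \; x \in \R^{d}.
\end{equation}
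This is the base case. It will be arranged in lemma \ref{llow} by the choice of $R$. Choose smooth functions of one variable as follows.

\begin{enumerate}
\item $f(0) = 0$, $f \leq 1$, $f' > 0$ on $(-\infty, 1)$, and $f < -d$ outside $(-\delta, 1 + \delta)$.
\item $0 \leq \eta \leq 1$, $\eta$ has compact support in $(-1, 1)$, and $\eta = 1$ on $[-\delta, 1 - \delta]$. Put $m = \eta/f'$.
\item $0 \leq \varphi \leq 1$, $\varphi = 0$ on $(-\infty, n - 3d\delta]$, and $\varphi = 1$ on $[n - 2d\delta, \infty)$.
\item $\theta$ is nonincreasing, $\theta(0) = 1$, and $\theta = 0$ on $[1, \infty)$.
\end{enumerate}

\noindent These act on symmetric matrices by the spectral theorem. The map $B \mapsto m(B)$ is smooth, and it is bounded together with each of its derivatives. For each $(t,x)$ solve the ordinary differential equations
\begin{equation}\label{ode}
\partial_{s} B_{s} = \kappa \sym (m(B_{s}) H_{s}), \qquad \partial_{s} a_{s} = \varphi(\tr B_{s}), \qquad B_{0} = 0, \quad a_{0} = 0,
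\end{equation}
for $s \geq 0$, where $\sym$ is the symmetric part. The solution is smooth in $x$ and $C^{1}$ in $t$. Define
\begin{equation}
\Gamma_{s} = \theta(a_{s}) m(B_{s}), \qquad \Theta_{s} = \kappa \int_{0}^{s} \Gamma_{s'} H_{s'} ds', \qquad \sigma(x) = \sup \{ s : a_{s}(x) < 2 \}.
\end{equation}
For $s < 0$, give $B$, $a$, $\Gamma$, $\Theta$ their values at $s = 0$. If $s > \sigma(x)$, then $\Gamma_{s}$ vanishes in a neighborhood of $(t,x)$.

For $0 \leq s \leq \sigma(x)$ let $D_{s}(x)$ be given by (\ref{diss}) with $\Pi = \eta(B_{s}(x))$. For all other $s$ let $D_{s}(x) = 0$. Since $m^{2} \lesssim \eta$, (\ref{shift}) shows that for $0 \leq s \leq \sigma(x)$ and $i = 0, 1$,
\begin{equation}\label{tang}
\av{|m(B_{s}(x)) r \nabla \omega|^{2}}^{1/2} \lesssim D_{s}(x), \qquad r^{i} |m(B_{s}(x)) \nabla^{i} H_{s}(x + rh)| \lesssim e^{|h|^{2}} D_{s}(x).
\end{equation}

\begin{theorem}\label{tind}
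For $0 \leq s \leq \sigma(x)$ we have $-\delta \leq B_{s} \leq 1 + \delta$ and
\begin{equation}\label{ind}
\zeta_{s} + \int_{0}^{s} D_{s'}^{2} ds' \leq \frac{d + 1}{\kappa}, \qquad |Y_{s}| \lesssim r D_{s},
\end{equation}
\begin{equation}\label{crude}
\av{e^{|\xi|^{2}/4} r^{2} |\nabla \omega_{s}|^{2}} \lesssim \kappa^{-1}, \qquad r^{i} |\nabla^{i} H_{s}| \lesssim \kappa^{-1/2} \quad (i = 0, 1, 2).
\end{equation}
For every $s$, $-\delta \leq \sym \Theta_{s} \leq 1 + \delta$. If $a_{s} \geq 1$, then $\tr \Theta_{s} \geq n - 3d\delta$.
\end{theorem}

\pf Let $[0, s^{\ast})$, $s^{\ast} \leq \sigma(x)$, be the largest interval on which $-\delta < B_{s} < 1 + \delta$ and $\tr B_{s} < n - d\delta$. On this interval at most $n - 1$ eigenvalues of $B_{s}$ exceed $1 - \delta$. Thus $\tr(1 - \eta(B_{s})) \leq n - 1 \leq k$, and lemma \ref{lmono} gives
$$\partial_{s} \tr f(B_{s}) = \kappa \tr(\eta(B_{s}) H_{s}) \geq \kappa (\partial_{s} \zeta_{s} + D_{s}^{2}).$$
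By (\ref{base}), $\zeta_{0} \leq 1$. Hence
$$d \geq \tr f(B_{s}) \geq \kappa \Big( \zeta_{s} + \int_{0}^{s} D_{s'}^{2} ds' \Big) - 1 \geq -1.$$
This proves (\ref{ind}) up to $s^{\ast}$. It also shows that $f \geq -d$ at every eigenvalue, so no eigenvalue reaches $-\delta$ or $1 + \delta$.

If $s^{\ast} < \sigma(x)$, it follows that $\tr B_{s^{\ast}} = n - d\delta$. Let $s_{1} < s^{\ast}$ be the last point at which $\tr B = n - 2d\delta$. On $[s_{1}, s^{\ast}]$ we have $\partial_{s} a = 1$, so $s^{\ast} - s_{1} \leq 2$. Then (\ref{tang}) and (\ref{ind}) give $d\delta \lesssim \kappa \int_{s_{1}}^{s^{\ast}} D \lesssim \kappa^{1/2}$, which is false for small $\kappa$. Therefore $s^{\ast} = \sigma(x)$. The bounds (\ref{crude}) follow from (\ref{grad}), (\ref{base}), (\ref{ind}) and (\ref{shift}).

Finally, integration by parts gives
$$\sym \Theta_{s} = \theta(a_{s}) B_{s} - \int_{0}^{s} \theta'(a_{s'}) \varphi(\tr B_{s'}) B_{s'} ds'.$$
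This is a convex combination of matrices $B_{s'}$ with $s' \leq \sigma(x)$. If $a_{s} \geq 1$, only matrices with $\varphi(\tr B_{s'}) > 0$ occur. \done

\noindent Next we show that the coefficients vary slowly. Write
$$[F]_{\lambda}(s) = \int_{0}^{s} e^{-\lambda(s - s')} F(s') ds', \qquad \beta_{s} = \kappa [D]_{1/2}(s), \qquad \tilde{\beta}_{s} = \beta_{s} + |\theta(a_{s}) - \theta(a_{s - 2})|.$$
For $F \geq 0$ and $\lambda < \lambda'$ we have $[[F]_{\lambda}]_{\lambda'} \leq (\lambda' - \lambda)^{-1} [F]_{\lambda}$. Also $e^{s/2} \beta_{s}$ is nondecreasing. By (\ref{ind}), Young's inequality and the monotonicity of $\theta(a_{s})$, at every $x$,
\begin{equation}\label{beta}
\sup_{s} \beta_{s}^{2} + \int_{0}^{\infty} \beta_{s}^{2} ds + \sum_{i \geq 1} \beta_{i}^{2} \lesssim \kappa, \qquad \int_{0}^{\infty} \tilde{\beta}_{s}^{2} ds \lesssim 1.
\end{equation}

\begin{lemma}\label{ltwo}
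For $s \geq 0$ we have $r |\nabla \Gamma_{s}| \lesssim \beta_{s}$. If $z = x + r_{s} \xi$, then
\begin{equation}\label{two}
|\Theta_{s}(x) - \Theta_{s - 2}(z)| \lesssim \beta_{s}(x) e^{|\xi|^{2}/8}, \qquad |\Gamma_{s}(x) - \Gamma_{s - 2}(z)| \lesssim \tilde{\beta}_{s}(x) e^{|\xi|^{2}/8}.
\end{equation}
\end{lemma}

\pf We first prove that for $z = x + r_{s} h$,
\begin{equation}\label{same}
|\Gamma_{s}(z) - \Gamma_{s}(x)| + |\Theta_{s}(z) - \Theta_{s}(x)| \lesssim L \beta_{s}(x), \qquad L = |h| e^{|h|^{2}}.
\end{equation}
Let $s_{1} = \min(s, \sigma(x), \sigma(z))$. For $s' \leq s_{1}$, use (\ref{crude}) at $z$ and (\ref{tang}) at $x$ to get
$$|\partial_{s'} (B_{s'}(z) - B_{s'}(x))| \lesssim \kappa^{1/2} |B_{s'}(z) - B_{s'}(x)| + \kappa L e^{-(s - s')} D_{s'}(x).$$
For small $\kappa$, Gronwall's inequality and then (\ref{ode}) give
$$|B_{s'}(z) - B_{s'}(x)| + |a_{s'}(z) - a_{s'}(x)| \lesssim \kappa L e^{-(s - s')} [D]_{3/4}(s') \leq \mathcal{E}(s'),$$
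where $\mathcal{E}(s') = L e^{-(s - s')/2} \beta_{s}(x)$. Therefore, for $s' \leq s_{1}$,
\begin{equation}\label{same2}
\aligned
|\Gamma_{s'}(z) - \Gamma_{s'}(x)| &\lesssim \mathcal{E}(s'), \\
|(\Gamma H)_{s'}(z) - (\Gamma H)_{s'}(x)| &\lesssim \kappa^{-1/2} \mathcal{E}(s') + L e^{-(s - s')} D_{s'}(x).
\endaligned
\end{equation}
These bounds persist for $s_{1} < s' \leq s$. Indeed, in that case $a_{s_{1}} = 2$ at one of the two points. If $a_{s_{1}} \geq 1$ at the other, $\Gamma_{s'}$ vanishes at both. If not, then $1 \lesssim \mathcal{E}(s_{1}) \leq \mathcal{E}(s')$, and it is enough to know that $|\Gamma| \lesssim 1$ and $|\Gamma H| \lesssim \kappa^{-1/2}$ everywhere. Taking $s' = s$ in the first line of (\ref{same2}) and integrating the second proves (\ref{same}).

Letting $h \rightarrow 0$ bounds $\nabla \Gamma$. For (\ref{two}), apply (\ref{same}) at $s - 2$ with $h = e^{-2} \xi$ (there is nothing to compare if $s \leq 2$). Then pass from $s - 2$ to $s$ at the point $x$, using $|\partial_{s} \Theta| \lesssim \kappa D$ and $|\partial_{s} \Gamma| \lesssim \kappa D + |\partial_{s} \theta(a_{s})|$. \done

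\begin{lemma}\label{lder}
We have $r^{2} |\nabla^{2} \Gamma| \lesssim 1$ and $|H| \lesssim r \tilde{\gamma}$. For $\rho \, dx$-almost every $x$, with norms in $L^{2}((0, \infty), ds)$,
\begin{equation}\label{der}
\| r \nabla^{2} \Gamma \| \lesssim \kappa \| \tilde{\gamma} \|, \qquad \| r \partial_{t} \Gamma \| \lesssim \kappa^{1/2} (\| \gamma \| + c^{\ast}).
\end{equation}
\end{lemma}

\pf Since $|\nabla^{2} \omega| \leq |\nabla^{2} \ell| + |\nabla \ell|^{2}$, (\ref{shift}) gives $r^{i} |\nabla^{i} H| \lesssim r \tilde{\gamma}$ for $i \leq 2$. For the claims about $\Gamma$ we may assume $s \leq \sigma(x)$. Then $F = r |\nabla H| + r^{2} |\nabla^{2} H|$ satisfies $F \lesssim \min(\kappa^{-1/2}, r \tilde{\gamma})$.

The linearization of the equation for $B$ has coefficients $O(\kappa^{1/2})$, so its propagator from $s'$ to $s$ is bounded by $e^{(s - s')/4}$. Differentiating (\ref{ode}) once gives $r |\nabla B| + r |\nabla a| \lesssim \kappa [F]_{3/4}$. By Cauchy--Schwarz, $(\kappa [F]_{3/4})^{2} \lesssim \kappa^{2} [F^{2}]_{5/4} \lesssim \kappa [F]_{5/4}$. Differentiating twice therefore gives
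$$r^{2} |\nabla^{2} B| + r^{2} |\nabla^{2} a| \lesssim \big[ \kappa F + \kappa [F]_{5/4} \big]_{7/4} \lesssim \kappa [F]_{5/4}.$$
Thus $r^{2} |\nabla^{2} \Gamma| \lesssim \kappa [F]_{5/4} \lesssim \min(1, \kappa r [\tilde{\gamma}]_{1/4})$. This proves the claims about $\nabla^{2} \Gamma$.

In the same way $r |\partial_{t} \Gamma| \lesssim \kappa [\, r |m(B) \partial_{t} H| \,]_{3/4}$. Freeze $c = c_{s}(x)$. By (\ref{cons}),
\begin{equation}\label{omegat}
\partial_{t} \omega = -\chi (\dv V + V \cdot \nabla \ell) = -\chi \dv V - (V - c) \cdot \nabla \omega - c \cdot \nabla \omega.
\end{equation}
Insert this in $\partial_{t} H(x) = -2 \av{(\xi \otimes \xi - 1) \partial_{t} \omega}$. By (\ref{poinc}) and (\ref{crude}) the first two terms contribute $O(\kappa^{-1/2} \gamma/r)$. The third contributes $-(c \cdot \nabla) H$. Hence (\ref{tang}) gives $r |m(B) \partial_{t} H| \lesssim \kappa^{-1/2} \gamma + c^{\ast} D$, and (\ref{ind}) completes the proof. \done

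\section{The frequency localized interaction Morawetz estimate}

For a positive integer $N$ define
\begin{equation}\label{action}
X_{s} = \kappa \Gamma_{s} Y_{s}, \qquad X = \int_{0}^{N} X_{s} ds, \qquad M(t) = \int X \cdot j \, dx, \qquad \cB = \sym \Theta_{N}.
\end{equation}
This is the action (\ref{heur}). The field $X$ has the regularity required in (\ref{virial}). By lemma \ref{ltwo}, (\ref{ind}) and (\ref{beta}),
\begin{equation}\label{gradX}
|\nabla X - \Theta_{N}| \lesssim \kappa \int_{0}^{N} \beta_{s} D_{s} ds \lesssim \kappa.
\end{equation}
From now on, integrals in $s$ are over $[0, N]$ unless limits are shown. We abbreviate
$$\Lambda_{s} = \Gamma_{s}(x) - \Gamma_{s - 2}(z), \qquad U_{s} = \frac{G_{r} * (\Gamma_{s} j)}{\rho_{s}}, \qquad \pi_{s} = \rho_{s} \bar{\chi}_{s}.$$
By (\ref{chi}) and (\ref{diffcond}),
\begin{equation}\label{gradU}
\nabla \pi = \rho_{s} \nabla \omega, \qquad r \nabla U(z) = \Gamma_{s - 2}(z) \, r \nabla V(z) - \Ex[(\Lambda v(x)) \otimes y | z].
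\end{equation}
We begin with the terms of (\ref{virial}) that contain the velocity.

\begin{lemma}\label{lvel}
\begin{equation}
\int \rho \, [v \cdot \partial_{t} X + v \cdot \Theta_{N} v] \leq (1 + \delta) \int \rho |v|^{2} + C \kappa^{1/2} A^{2}.
\end{equation}
\end{lemma}

\pf The part of $\partial_{t} X$ in which the derivative falls on $\Gamma$ is bounded by
$$\kappa \int |\partial_{t} \Gamma| |Y| ds \lesssim \kappa \| r \partial_{t} \Gamma \| \| D \| \lesssim \kappa (\| \gamma \| + c^{\ast}).$$
By lemma \ref{lorth} it contributes $O(\kappa A^{2})$. We treat the rest in two steps.\vspace{3mm}

\noindent \textbf{Step 1, passing to the Galilean frame:} Since $\Gamma$ is symmetric, (\ref{omegat}) gives
$$\int \rho \, v \cdot \Gamma \partial_{t} Y = 2r^{2} \int \dv(\rho_{s} U) \partial_{t} \omega = -2r^{2} \int \rho_{s} \chi (\dv V + V \cdot \nabla \ell)(\dv U + U \cdot \nabla \ell).$$
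Using $\nabla^{2} \pi = \rho_{s} \nabla^{2} \omega + \rho_{s} \chi \nabla \ell \otimes \nabla \ell$, one checks the identity
\begin{equation}\label{otto}
\aligned
&\rho_{s} \chi (\dv V + V \cdot \nabla \ell)(\dv U + U \cdot \nabla \ell) + \rho_{s} U \cdot (\nabla^{2} \omega) V \\
&\qquad = \rho_{s} (\chi - \bar{\chi}) \dv V \dv U + \pi \tr(\nabla V \nabla U) \\
&\qquad \quad + \dv \big[ V (U \cdot \nabla \pi) + \pi (V \dv U - (V \cdot \nabla) U) \big].
\endaligned
\end{equation}
This is the formula for the second variation of an internal energy under transport; see \cite{O}. We claim that
\begin{equation}\label{Ubound}
\iint \rho_{s} \chi^{2} r^{2} |\nabla U|^{2} dz \, ds \lesssim \kappa^{-1} A^{2}.
\end{equation}
We have $\chi |y| \leq |\xi| + r |\nabla \omega|$. So by (\ref{gradU}), (\ref{orth}) and (\ref{beta}) it suffices to show
$$\av{|\Lambda|^{2} (|\xi|^{2} + r^{2} |\nabla \omega|^{2})} \lesssim \kappa^{-1} \tilde{\beta}_{s}(x)^{2}.$$
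If $s \leq \sigma(x)$, this follows from (\ref{two}) and (\ref{crude}). If $s > \sigma(x)$, then $\Lambda \neq 0$ forces $s - 2 \leq \sigma(z)$. At such $z$, lemma \ref{lgrad} and (\ref{wider}) give $r^{2} |\nabla \omega_{s}(z)|^{2} \lesssim 1 + \zeta_{s - 2}(z) \lesssim \kappa^{-1}$, and we use (\ref{two}) again. This proves (\ref{Ubound}).

For almost every $s$ the vector field in brackets in (\ref{otto}) and all the other terms are integrable, so the divergence integrates to zero. After multiplication by $\kappa r^{2}$ and integration in $z$ and $s$, the middle line of (\ref{otto}) is $O(\kappa^{1/2} A^{2})$ by (\ref{Ubound}) and (\ref{orth}). The remaining term is
$$2r^{2} \int \rho_{s} U \cdot (\nabla^{2} \omega) V = -\int \rho \, v \cdot \Gamma H c_{s} + 2 \int \rho \, v \cdot \av{\Gamma(x) r^{2} (\nabla^{2} \omega)(V - c_{s}(x))}.$$
By Gaussian integration by parts, the last average equals
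$$\av{(\Gamma(x) r \nabla \omega) \, (\xi \cdot (V - c_{s}(x)) - r \dv V)},$$
which is $O(D\gamma)$ by (\ref{tang}) and (\ref{poinc}). Replacing $c_{s}$ by $c_{\lceil s \rceil}$ in $\Gamma H c_{s}$ costs $O(D |c_{s} - c_{\lceil s \rceil}|)$. Since $\kappa \| D \| \lesssim \kappa^{1/2}$, lemma \ref{lorth} yields
\begin{equation}\label{step1}
\int \rho \, v \cdot \partial_{t} X = -\sum_{i = 1}^{N} \int \rho \, v \cdot (\Theta_{i} - \Theta_{i - 1}) c_{i} + O(\kappa^{1/2} A^{2}).
\end{equation}

\noindent \textbf{Step 2, summing over frequencies:} Let $\Delta_{i} = V_{i + 1}(z_{i + 1}) - V_{i}(z_{i})$ for $1 \leq i < N$, and $\Delta_{N} = v(x) - V_{N}(z_{N})$. These are martingale differences, so $\sum \Ex |\Delta_{i}|^{2} \leq \int \rho |v|^{2}$. Summation by parts in (\ref{step1}) gives
$$\int \rho \, [v \cdot \partial_{t} X + v \cdot \Theta_{N} v] = \sum_{i = 1}^{N} \Ex[v(x) \cdot \Theta_{i}(x) \Delta_{i}] + O(\kappa^{1/2} A^{2}).$$
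By (\ref{two}), (\ref{beta}) and Cauchy--Schwarz, replacing $\Theta_{i}(x)$ by $\Theta_{i - 2}(z_{i})$ changes the sum by at most
$$C \Big( \int \rho |v|^{2} \sum_{i} \beta_{i}^{2} \Big)^{1/2} \Big( \sum_{i} \Ex |\Delta_{i}|^{2} \Big)^{1/2} \lesssim \kappa^{1/2} A^{2}.$$
The matrix $\Theta_{i - 2}(z_{i})$ is bounded and $\mathcal{F}_{i}$-measurable. Therefore, by theorem \ref{tind},
$$\Ex[v(x) \cdot \Theta_{i - 2}(z_{i}) \Delta_{i}] = \Ex[\Delta_{i} \cdot \Theta_{i - 2}(z_{i}) \Delta_{i}] \leq (1 + \delta) \Ex |\Delta_{i}|^{2}.$$
Summing in $i$ proves the lemma. \done

\begin{lemma}\label{lquant}
$\left| \int \rho \, q \cdot \nabla \dv X \right| \lesssim \kappa A^{2}$.
\end{lemma}

\pf Summing over repeated indices,
$$\nabla \dv X_{s} = \kappa \Gamma_{ab} \nabla H_{ab} + \kappa \, O(|\nabla \Gamma| |H| + |\nabla^{2} \Gamma| |Y|).$$
By lemmas \ref{ltwo} and \ref{lder}, the integral in $s$ of the error is at most
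$$C \kappa (\| \beta \| \| \tilde{\gamma} \| + \| r \nabla^{2} \Gamma \| \| D \|) \lesssim \kappa \| \tilde{\gamma} \|,$$
which is acceptable by (\ref{orth}). For the main term,
$$\int \rho \, \Gamma_{ab} \, q \cdot \nabla H_{ab} = -2 \Ex \big[ (q(x) \cdot \xi) \, (\Gamma_{s - 2}(z) + \Lambda)_{ab} \, r \partial_{a} \partial_{b} \omega(z) \big].$$
Now $\Ex[q(x) \cdot \xi | z] = -r \Delta \rho_{s}/\rho_{s} = -r (\Delta \ell + |\nabla \ell|^{2})$, so the part with $\Gamma_{s - 2}(z)$ is $O(\int \rho \tilde{\gamma}^{2})$. By (\ref{two}) the part with $\Lambda$ is $O(\int \rho |q| \tilde{\beta} \tilde{\gamma})$. Integrate in $s$ and use (\ref{orth}) and (\ref{beta}). \done

\begin{lemma}\label{lbmo}
$\| \cB \|_{BMO} \lesssim \kappa^{1/2}$.
\end{lemma}

\pf By (\ref{gradX}) it is enough to estimate $\nabla X$. Let $h_{s} = \kappa D_{s} + \beta_{s}$, so that $\int h_{s}^{2} ds \lesssim \kappa$ at every point. By (\ref{tang}), theorem \ref{tind} and lemmas \ref{ltwo} and \ref{lder},
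$$r^{-1} |X_{s}| + |\nabla X_{s}| + r |\nabla^{2} X_{s}| \lesssim h_{s}.$$
Let $Q$ be a ball of radius $r_{s_{0}}$, $s_{0} \in \R$. The gradient of $\int_{s \leq s_{0}} \nabla X_{s} ds$ is $O(\kappa^{1/2}/r_{s_{0}})$, so this part oscillates by $O(\kappa^{1/2})$ on $Q$. Let $\psi \geq 0$ be a standard cutoff, equal to $1$ on $Q$ and supported in $2Q$. For $s_{0} \leq s \leq s'$, moving the derivative off $X_{s'}$ gives
$$\Big| \int \psi \, \nabla X_{s} : \nabla X_{s'} \, dx \Big| \lesssim e^{-(s' - s)} \int_{2Q} h_{s} h_{s'} dx.$$
Hence $\int_{Q} | \int_{s > s_{0}} \nabla X_{s} ds |^{2} dx \lesssim \kappa |Q|$. \done

\noindent It remains to bound $M$ itself. We use the quantity
\begin{equation}
\mu(t) = \int_{\R} \min(1, e^{5s}) \, r^{2} \int \rho_{s} \chi_{s}^{2} \, dz \, ds.
\end{equation}
Since $\chi^{2} \leq w^{2/(d - 2)}$ and $k \leq d - 2$,
\begin{equation}\label{mufinite}
\mu(t) \leq \epsilon^{-\frac{2}{d - 2}} \int_{0}^{\infty} \min(1, (R/r)^{5}) (r + r^{3}) \| G_{r} * \rho(t) \|_{L^{d/(d - 2)}}^{d/(d - 2)} dr.
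\end{equation}
Thus $\mu$ is finite and continuous, even when the mass is infinite.

\begin{lemma}\label{lsize}
$|M| \lesssim \kappa A \mu^{1/2}$.
\end{lemma}

\pf By (\ref{gradU}), $\int j \cdot \Gamma Y = -2r^{2} \int U \cdot \nabla \pi = 2r^{2} \int \pi \dv U$, and so
$$\Big| \int j \cdot \Gamma Y \Big| \lesssim r \, \Ex \big[ \chi \, r |\nabla V| + \chi |y| |\Lambda| |v| \big] \lesssim \big( r^{2} \Ex[\chi^{2} (1 + |y|^{2})] \big)^{1/2} \Big( \int \rho (\gamma^{2} + \tilde{\beta}^{2} |v|^{2}) \Big)^{1/2}.$$
Because $y = \xi - \Ex[\xi | z]$, (\ref{wider}) gives
\begin{equation}\label{moment}
\Ex[\chi^{2} (1 + |y|^{2})] \leq \Ex[\chi^{2} (1 + |\xi|^{2})] \lesssim \int \rho_{s - 1} \chi_{s - 1}^{2}.
\end{equation}
Now apply Cauchy--Schwarz in $s$. \done

\noindent The next lemma does not assume (\ref{base}).

\begin{lemma}\label{llow}
For each $\epsilon > 0$ there is $C_{\ast} = C_{\ast}(u_{0}, \epsilon)$ with the following property. For every $[0, T] \subset I$ one can choose $R$ so that, for all $t \in [0, T]$, (\ref{base}) holds and
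$$\mu(t)^{1/2} \leq C(d) \Big( C_{\ast} + \int_{0}^{T} A \Big).$$
\end{lemma}

\pf Implicit constants in this proof depend only on $d$. Let $Z = \int_{0}^{T} A$. By Cauchy--Schwarz, $|\partial_{t} \rho_{s}| = |\dv G_{r} * j| \lesssim r^{-1 - d/2} \rho_{s}^{1/2} A$. Hence
$$(r^{d - 2} \rho_{s}(t))^{1/2} \leq (r^{d - 2} \rho_{s}(0))^{1/2} + C_{1} r^{-2} Z, \qquad C_{1} = C_{1}(d).$$
Approximating $\rho(0)$ in $L^{d/(d - 2)}$ by test functions shows that $r^{d - 2} \| G_{r} * \rho(0) \|_{L^{\infty}}$ and $\| G_{r} * \rho(0) \|_{L^{d/(d - 2)}}$ tend to zero as $r \rightarrow \infty$. By (\ref{mufinite}), $\mu(0) = o(R^{4})$ as $R \rightarrow \infty$. Choose $R_{0}(u_{0}, \epsilon) \geq 1$ so that
$$r^{d - 2} \| G_{r} * \rho(0) \|_{L^{\infty}} \leq \frac{\epsilon}{4} \quad (r \geq R_{0}), \qquad \mu(0)^{1/2} \leq \frac{\epsilon^{1/2} R^{2}}{2C_{1}} \quad (R \geq R_{0}),$$
and set $R^{2} = R_{0}^{2} + 2C_{1} \epsilon^{-1/2} Z$. For $r \geq R$ we then have $r^{k} \rho_{s}(t) \leq r^{d - 2} \rho_{s}(t) \leq \epsilon$, which is (\ref{base}). Also $\mu(0)^{1/2} \leq C_{\ast} + Z$, where $C_{\ast} = \epsilon^{1/2} R_{0}^{2}/2C_{1}$.

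Next, $\partial_{t} (\rho_{s} \chi^{2}) = -\chi^{2} (3 - 2\chi) \dv G_{r} * j$. Therefore $\mu$ is absolutely continuous and
$$|\mu'| \lesssim \int \rho |v| \int_{\R} F_{s} \, r \, ds \, dx, \qquad F_{s}(x) = \min(1, e^{5s}) \av{|\xi| \chi_{s}^{2}} \lesssim 1.$$
Since $\int_{s}^{\infty} F_{s'} r_{s'} ds' \lesssim r_{s}$, we have $(\int_{\R} F r \, ds)^{2} \lesssim \int_{\R} F r^{2} ds$. By (\ref{moment}), the integral of the right side against $\rho \, dx$ is $O(\mu)$. Thus $|\mu'| \lesssim A \mu^{1/2}$, and the lemma follows. \done

\noindent \emph{Proof of theorem \ref{tmor}:} It suffices to obtain (\ref{m1})--(\ref{m3}) with $3d\delta$ in place of $\delta$. We choose $\kappa$ depending on $\delta$, then $\epsilon$ depending on $\kappa$, then $R$ by lemma \ref{llow}, and finally $N$. For small $\kappa$, (\ref{m2}) follows from (\ref{virial}), (\ref{gradX}) and lemmas \ref{lvel} and \ref{lquant}. The bound (\ref{m3}) follows from lemmas \ref{lsize} and \ref{llow}. The first two parts of (\ref{m1}) follow from theorem \ref{tind} and lemma \ref{lbmo}.

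For the last part of (\ref{m1}) we use the argument of \cite{He}. Suppose $\tr \cB(x) < n - 3d\delta$. By theorem \ref{tind}, $a_{N}(x) < 1$, so $N \leq \sigma(x)$. By (\ref{base}), (\ref{ind}) and lemma \ref{lgrad}, $w_{s}(x) \lesssim e^{(d + 1)/\kappa}$ for all $s \leq N$. Let $u^{(r)}(x)$ be the mean of $u$ over the ball of radius $r$ about $x$, and let $g$ be the Hardy--Littlewood maximal function of $\nabla u$. With $\lambda^{2} = \epsilon e^{(d + 1)/\kappa}$, at almost every such $x$,
$$|u^{(r)}(x)| \lesssim \lambda r^{-2/\alpha} \quad (r \geq r_{N}), \qquad |u(x) - u^{(r)}(x)| \lesssim r g(x) \quad (r > 0).$$
Define $r_{\ast}$ by $\lambda r_{\ast}^{-2/\alpha} = r_{\ast} g(x)$ and take $r = \max(r_{\ast}, r_{N})$. This gives
$$|u(x)|^{\alpha + 2} \lesssim \lambda^{\alpha} g(x)^{2} + |u(x) - u^{(r_{N})}(x)|^{\alpha + 2}.$$
The first term contributes at most $\delta A^{2}$ to the integral if $\epsilon$ is small. The second contributes at most $\delta$ if $N$ is large, uniformly on $[0, T]$, because $u([0, T])$ is compact in $L^{\alpha + 2}$. \done

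\section{Finite time blowup}

\begin{lemma}\label{lode}
Let $u$ be a solution on $I \ni 0$ with $u(t) \neq 0$ for all $t$. Suppose there is $c > 0$ such that, for all sufficiently small $\delta$ and all $[0, T] \subset I$, the function in theorem \ref{tmor} satisfies $M' \leq -c(1 + A)^{2}$. Then $\sup I < \infty$.
\end{lemma}

\pf Suppose $[0, \infty) \subset I$. Fix a small $\delta$ with $3\delta (1 + A(0)) \leq c$, and put
$$K(T) = \int_{0}^{T} (1 + A)^{2} dt, \qquad Z(T) = C_{\ast} + \int_{0}^{T} (1 + A) dt.$$
By (\ref{m3}), $cK(T) \leq \delta (A(0) + A(T)) Z(T)$. Hence $3K \leq ZZ'$ for every $T$. Then $K' = (Z')^{2} \geq 3KZ'/Z$, so $K/Z^{3}$ is nondecreasing. For $T \geq 1$ we obtain
$$Z' \geq \frac{3K}{Z} \geq \frac{3K(1)}{Z(1)^{3}} Z^{2}.$$
No positive function on $[1, \infty)$ satisfies this inequality. \done

\noindent We have $\frac{2\alpha}{\alpha + 2} P = \alpha (A^{2} - 2E)$. Inserting (\ref{m1}) in (\ref{m2}) therefore gives, for $\delta \leq 1$,
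\begin{equation}\label{large}
M' \leq -(n\alpha - 4) A^{2} + 2n\alpha E + C(d, \alpha, E) \, \delta (1 + A^{2}).
\end{equation}

\noindent \emph{Proof of theorem \ref{tsuper}:} If (\ref{liminf}) fails, then after a time translation there is $c > 0$ with $(n\alpha - 4) A^{2} - 2n\alpha E \geq 2c(1 + A)^{2}$ for all $t \geq 0$. In particular $u(t) \neq 0$. Now (\ref{large}) contradicts lemma \ref{lode}. Negative half lines are handled by the symmetry $u(t) \mapsto \bar{u}(-t)$. \done

\noindent From now on $\alpha = \frac{4}{d - 2}$, so $n = d - 1$. Let $2^{\ast} = \frac{2d}{d - 2}$. For real $\phi \in \dot{H}^{1}$ define
$$J(\phi, \cB) = \int \nabla \phi \cdot (1 - \cB) \nabla \phi \, dx + \frac{1}{d} \int (\tr \cB - d + 2) |\phi|^{2^{\ast}} dx.$$
Then (\ref{m2}) reads
\begin{equation}\label{sharp}
M' \leq 8E(u_{0}) - 4J(|u|, \cB) + \delta (A^{2} + P).
\end{equation}
We bound $J$ from below, first for a constant matrix.

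\begin{lemma}\label{lconst}
Let $\phi \in \dot{H}^{1}$ be real, with $E(\phi) < E(W)$ and $\| \nabla \phi \|_{L^{2}}^{2} < \int |\phi|^{2^{\ast}}$. If $\cB$ is constant, $0 \leq \cB \leq 1$ and $\tr \cB \geq d - 1$, then $J(\phi, \cB) \geq 2E(W)$.
\end{lemma}

\pf Let $a = \frac{1}{d} \int |\phi|^{2^{\ast}}$ and $\mathcal{K} = \int \nabla \phi \otimes \nabla \phi$, and let $b > 0$ be the least eigenvalue of $\mathcal{K}$. The sharp Sobolev inequality says $a^{d - 2} E(W)^{2} \leq (\frac{1}{d} \tr \mathcal{K})^{d}$. Since $\tr \mathcal{K} < da$, this gives $a > E(W)$. Applying it after a volume preserving linear change of variables which makes $\mathcal{K}$ scalar gives
$$a^{d - 2} E(W)^{2} \leq \det \mathcal{K}.$$
Write $\tr \mathcal{K} - b = (d - 1 + \lambda) a$. By the arithmetic-geometric mean inequality, $\det \mathcal{K} \leq e^{\lambda} b a^{d - 1}$. Thus
$$E(W)^{2} \leq e^{\lambda} ab, \qquad 0 < \frac{b}{a} < 1 - \lambda, \qquad 2E(\phi) = (1 + \lambda) a + b.$$
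Suppose $\lambda \geq 0$. Then $E(\phi) > 0$, and $\tau \mapsto (1 + \lambda + \tau)^{2}/\tau$ decreases on $(0, 1 - \lambda]$. Therefore
$$4E(\phi)^{2} \geq \frac{4ab}{1 - \lambda} \geq 4e^{\lambda} ab \geq 4E(W)^{2},$$
contrary to hypothesis. So $\lambda < 0$, and $a + b \geq 2\sqrt{ab} \geq 2E(W)$. With $g = \tr(1 - \cB) \in [0, 1]$,
$$J(\phi, \cB) \geq gb + (2 - g) a = g(a + b) + (1 - g) 2a \geq 2E(W).$$
\done

\begin{lemma}\label{lvar}
Given $E_{0} < E(W)$ and $c_{0}, A_{0} > 0$, there is $\delta_{0} > 0$ with the following property. Suppose $\phi \in \dot{H}^{1}$ is real,
$$\| \nabla \phi \|_{L^{2}} \leq A_{0}, \qquad E(\phi) \leq E_{0}, \qquad \| \nabla \phi \|_{L^{2}}^{2} \leq \int |\phi|^{2^{\ast}} - c_{0},$$
$$-\delta_{0} \leq \cB \leq 1 + \delta_{0}, \qquad \| \cB \|_{BMO} \leq \delta_{0}, \qquad \int_{\{ \tr \cB < d - 1 - \delta_{0} \}} |\phi|^{2^{\ast}} \leq \delta_{0}.$$
Then $J(\phi, \cB) \geq E_{0} + E(W)$.
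\end{lemma}

\pf Otherwise there are counterexamples $\phi_{l}$, $\cB_{l}$ with $\delta_{l} \rightarrow 0$. We use the profile decomposition for bounded sequences in $\dot{H}^{1}$ from \cite{Ge}. Along a subsequence there are $\phi^{i} \in \dot{H}^{1}$, each a weak limit of translates and $\dot{H}^{1}$ rescalings of $\phi_{l}$, such that
$$\sum_{i} \| \nabla \phi^{i} \|_{L^{2}}^{2} \leq \lim_{l} \| \nabla \phi_{l} \|_{L^{2}}^{2}, \qquad \sum_{i} \int |\phi^{i}|^{2^{\ast}} = \lim_{l} \int |\phi_{l}|^{2^{\ast}}.$$
At least one profile has $\| \nabla \phi^{i} \|_{L^{2}}^{2} < \int |\phi^{i}|^{2^{\ast}}$. The profiles without this property have nonnegative energy, and $\sum E(\phi^{i}) \leq E_{0} < E(W)$. Hence some profile $\phi$ satisfies the hypotheses of lemma \ref{lconst}. Our assumptions and $J$ are invariant under translation and scaling, so we may assume $\phi_{l} \rightarrow \phi$ weakly in $\dot{H}^{1}$ and almost everywhere.

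The $\cB_{l}$ are uniformly bounded and their $BMO$ norms tend to zero. A subsequence therefore converges, in $L^{1}_{loc}$ and almost everywhere, to a constant matrix $0 \leq \cB \leq 1$. Moreover $\tr \cB \geq d - 1$, since otherwise the last assumption and Fatou's lemma would give $\phi = 0$. Now
$$J(\phi_{l}, \cB_{l}) \geq \int |(1 + \delta_{l} - \cB_{l})^{1/2} \nabla \phi_{l}|^{2} + \frac{1}{d} \int (\tr \cB_{l} - d + 2)_{+} |\phi_{l}|^{2^{\ast}} - o(1),$$
and $(1 + \delta_{l} - \cB_{l})^{1/2} \nabla \phi_{l}$ converges weakly in $L^{2}$ to $(1 - \cB)^{1/2} \nabla \phi$. By lower semicontinuity, Fatou's lemma and lemma \ref{lconst}, $\liminf J(\phi_{l}, \cB_{l}) \geq 2E(W) > E_{0} + E(W)$. This is a contradiction. \done

\noindent \emph{Proof of theorem \ref{tmain}:} Let $u$ be the solution in theorem \ref{tlocal} and let $E_{0} = E(u_{0})$. If $A(t) = \| \nabla W \|_{L^{2}}$ at some time, the Sobolev inequality would give $E_{0} \geq E(W)$. By (\ref{hyp}) and continuity, $A(t)^{2} > dE(W)$ throughout the lifespan. Hence
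$$P - A^{2} = \frac{2A^{2} - 2dE_{0}}{d - 2} \geq c_{0}, \qquad c_{0} = \frac{2d}{d - 2} (E(W) - E_{0}) > 0.$$
Let $M$ be given by theorem \ref{tmor}. We estimate $M'(t)$ in two cases.\vspace{3mm}

\noindent \textbf{Case 1, $A(t)$ large:} By (\ref{large}) there are $A_{0}, c_{1} > 0$, depending only on $d$ and $E_{0}$, such that $M'(t) \leq -c_{1} (1 + A(t))^{2}$ whenever $A(t) \geq A_{0}$ and $\delta$ is small.\vspace{3mm}

\noindent \textbf{Case 2, $A(t) \leq A_{0}$:} Since $|\nabla |u|| \leq |\nabla u|$, the function $\phi = |u(t)|$ satisfies the first three hypotheses of lemma \ref{lvar}. By (\ref{m1}) the others hold once $\delta (1 + A_{0}^{2}) \leq \delta_{0}$. For small $\delta$, (\ref{sharp}) then gives
$$M'(t) \leq -4(E(W) - E_{0}) + \delta (A^{2} + P) \leq -\frac{E(W) - E_{0}}{(1 + A_{0})^{2}} (1 + A(t))^{2}.$$

\noindent In both cases the constant is independent of $\delta$ and $T$. By lemma \ref{lode} the forward lifespan is finite. The same argument applies to $\bar{u}(-t)$. $\Box$

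\end{document}
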